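# Exactly k-wise independent permutations with seed length O(k log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit sets of $n^{O(k)}$ permutations of $n$ points that are exactly $k$-wise uniform. This size is optimal up to the constant in the exponent. For $k\le n^{1-\varepsilon}$, each permutation and its inverse can be evaluated from its index in time $\mathrm{poly}(k,\log n)$. For every $k\le n$, such a set can be written down deterministically in time $n^{O(k)}$. The best previous explicit construction had size exponential in $n$, even for $k=4$. The proof turns the mending argument of O'Donnell and Zhao into an exact sampler.

## 1. Introduction

A family $(\pi_s)_{s\in[M]}$ of permutations of $[n]=\{1,\dots,n\}$ is *$k$-wise uniform*, or exactly $k$-wise independent, if a uniformly random member sends each $k$-tuple of distinct points to an exactly uniform such tuple. Its *seed length* is $\log_2M$. The size $M$ must be a multiple of
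$$(n)_k=n(n-1)\cdots(n-k+1)\ge n^{k/2}.$$

### Previous results

For $k=1,2,3$ and suitable $n$, cyclic shifts, affine maps and Möbius maps give optimal families. For $k\ge4$ and $n\ge25$, no subgroup other than $A_n$ and $S_n$ is $k$-wise uniform.

- Kaplan, Naor and Reingold [KNR] and Kassabov [Kas] constructed *approximately* $k$-wise uniform families with seed length $O(k\log n+\log(1/\delta))$ for error $\delta$. Finding explicit exact families was posed as an open problem in [KNR].
- Kuperberg, Lovett and Peled [KLP] proved that exact sets of size $n^{O(k)}$ exist. Their proof is nonconstructive, and they left an algorithmic version open.
- The best explicit construction I know of is due to Finucane, Peled and Yaari [FPY]. It has size at most $k^{2n}$ when $n$ and $k+1$ are powers of two. O'Donnell, Servedio and Paredes [OSP] record its seed length $\Theta(n)$ as the best known for every constant $k\ge4$.
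- Exact *weighted* distributions with small support can be found by linear programming [KM]. Alon and Lovett [AL] showed that sufficiently accurate approximate families support them. These results do not give weights with common denominator $n^{O(k)}$, or a sampler running in time $\mathrm{poly}(k,\log n)$. A recent analogue for unitary designs [DCM] also leaves efficient sampling open.
- Harvey and Sahami gave near-optimal explicit constructions of orthogonal arrays [HS1], and of rankwise independent permutations [HS2], for which only the relative order of the $k$ images must be uniform.

### New results

**Theorem 1.** Fix $\varepsilon>0$. For all $n\ge2$ and $1\le k\le n^{1-\varepsilon}$, there is a $k$-wise uniform family of $M\le n^{C_\varepsilon k}$ distinct permutations of $[n]$ with the following property. Given $n,k,s,x$, one can compute $M$, $\pi_s(x)$ and $\pi_s^{-1}(x)$ in deterministic worst-case time $\mathrm{poly}(k,\log n)$.

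**Theorem 2.** There is an absolute constant $C$ and a deterministic algorithm that, for all $n\ge 2$ and $1\le k\le n$, outputs a $k$-wise uniform set of at most $n^{Ck}$ distinct permutations in time $n^{O(k)}$.

These theorems answer the question of [KNR]. Theorem 2 makes the permutation theorem of [KLP] constructive for all parameters. I do not obtain fast evaluation when $k=n^{1-o(1)}$, and I have not optimized the constants.

### Method

O'Donnell and Zhao [OZ], sharpening [AGM, AAKMRX], repair an almost $k$-wise uniform distribution on the Boolean cube all at once. They mix in one distribution whose low-degree Fourier coefficients are a large negative multiple of the errors. It exists because every sufficiently small vector of low-degree coefficients is realized by some distribution.

We use this idea on $S_n$, with two additions.

1. We sample the repairing distribution without computing the errors. It suffices to express the error as a signed sum of small total weight and to inspect one random term (Section 3).
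2. We construct an approximate family whose error has such an expression (Sections 5 and 6). It composes a Thorp shuffle with an exactly $\lfloor k/2\rfloor$-wise uniform permutation, obtained recursively.

The Thorp shuffle [Tho] was also used for approximate independence in [KNR].

## 2. Samplers and listings

Let $X_j$ be the set of $j$-tuples of distinct points. For a signed measure $\mu$ on $S_n$, define the $X_j\times X_j$ matrix
$$P_j(\mu)(x,y)=\mu\{\pi:\pi x=y\}.$$
We use the same notation for a random permutation and its law. For independent $\theta,\sigma$ we have $P_j(\sigma\circ\theta)=P_j(\theta)P_j(\sigma)$.

Let $U$ be the uniform distribution on $S_n$, and let $J_j=P_j(U)$. Call $\mu$ *$j$-uniform* if $P_j(\mu)=J_j$. Write $\mu\equiv\mu'$ if $P_k(\mu)=P_k(\mu')$. Throughout,
$$r=2k,\qquad N=(n)_k.$$

*Fast* means deterministic time $\mathrm{poly}(k,\log n)$. A positive integer is *moderate* if it is at most $n^{O(k)}$ and can be computed fast. Implied constants are absolute in Sections 2–4 and may depend on $\varepsilon$ afterwards. We index tuples, subsets of size $O(k)$, and permutations of $O(k)$ points by integers in the standard fast ways.

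A *sampler with $Q$ seeds* is a deterministic algorithm whose output, on a uniform element of $[Q]$, has a specified law. It outputs a permutation as circuits for the permutation and its inverse. We may replace $Q$ by any multiple.

**Definition.** A *listing* of an $X_j\times X_j$ matrix $B$, with *length* $L$ and *denominator* $Q$, is an algorithm mapping $(x,s)\in X_j\times[L]$ to a sign $a(x,s)\in\{-1,0,1\}$ and a tuple $y(x,s)\in X_j$, such that
$$B(x,\cdot)=\frac1Q\sum_{s=1}^L a(x,s)\,\delta_{y(x,s)}.$$
Its *weight* is $L/Q$.

We use four elementary rules. In each, one call to the new algorithm makes at most one call to each given algorithm.

**(L1)** A sampler for $\mu$ with $Q$ seeds gives a listing of $P_j(\mu)$ with denominator $Q$ and weight 1. The matrix $J_j$ has a listing with denominator $(n)_j$ and weight 1.

**(L2)** By repeating terms, we can multiply the denominator by any positive integer without changing the weight. Multiplying the matrix by a rational $a/b$, with $b>0$, multiplies the weight by $|a|/b$ and the denominator by $b$.

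**(L3)** For a sum of matrices, pass to a common denominator and concatenate the listings. The weights add. For a product, feed the output tuple of the first listing into the second and multiply the signs. The weights multiply, and so do the denominators.

**(L4)** If the weight is at most 1, then given $x,y$ we can toss a coin with heads probability exactly $(1+B(x,y))/2$, using $2Q$ seeds. Choose $s\in[Q]$. If $s\le L$, $y(x,s)=y$ and $a(x,s)\ne0$, output heads exactly when $a(x,s)=1$. Otherwise toss a fair coin.

## 3. Exact mending

In this section $n>4k$.

**Theorem 3.** There is an absolute integer $c_0$ with the following property. Suppose that a distribution $\varphi$ on $S_n$ has a sampler with $Q$ seeds, and that $P_r(\varphi-U)$ has a listing with denominator $Q$ and weight at most $n^{-c_0k}$. Then we can construct a sampler for a $k$-uniform distribution whose number of seeds is $Q$ times a moderate integer.

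Each run makes at most one call in total to the given sampler and listing. It evaluates the sampled permutation, if any, on at most $k$ points, and takes $\mathrm{poly}(k,\log n,\log Q)$ further time. Its output is a permutation moving at most $6k$ points, composed with at most one sample of $\varphi$.

### 3.1 A signed solution

**Lemma 4.** There are a moderate integer $\Gamma$ and a random pair $(\zeta,\tau)\in\{\pm1\}\times S_n$ such that
$$\mu=\Gamma\,\mathbb E[\zeta\delta_\tau]$$
is $r$-uniform. The pair has a fast sampler with moderately many seeds, and $\tau$ moves at most $2r$ points.

*Proof.* For $r\le m\le n$, let $R_m$ be the law obtained by choosing a uniform $m$-set $V\subseteq[n]$ and permuting it uniformly. We claim that each entry of $P_r(R_m)$ is a polynomial in $m$ of degree at most $r$.

Fix $x,y\in X_r$, and split the event $\pi x=y$ according to $I=\{i:x_i\notin V\}$. Only sets $I$ on which $x$ and $y$ agree contribute. Put $s=r-|I|$ and $u=|\{x_i,y_i:i\notin I\}|$, so that $s\le u\le2s$. The contribution of $I$ is
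$$\frac{(m)_u(n-m)_{|I|}}{(n)_{u+|I|}}\cdot\frac1{(m)_s}
=\frac{(m-s)_{u-s}(n-m)_{|I|}}{(n)_{u+|I|}}.$$
This has degree $u-s+|I|\le r$, proving the claim.

Since $R_n=U$, Lagrange interpolation at $m=r,\dots,2r$ gives
$$J_r=\sum_{i=0}^r a_iP_r(R_{r+i}),\qquad
a_i=(-1)^{r-i}\binom{n-r}{i}\binom{n-r-i-1}{r-i}.$$
Let $\Gamma=\sum|a_i|\le(r+1)n^r$. Choose $i$ with probability $|a_i|/\Gamma$, set $\zeta=\operatorname{sgn}a_i$, and draw $\tau\sim R_{r+i}$. This can be done with $\Gamma\,(n)_{2r}\,(2r)!$ seeds. ∎

### 3.2 Realizing prescribed errors

For $z,y\in X_k$, let $\rho_{z,y}$ be the following permutation. It sends each $z_i$ to $y_i$. It sends the entries of $y$ not in $z$, in increasing order, to the entries of $z$ not in $y$. It fixes all other points. Define the *forcing* operation
$$\pi^{x\to y}=\rho_{\pi x,y}\circ\pi,$$
and let $\eta^{x\to y}$ be the image of a signed measure $\eta$ under it. Conditioning on $\pi x$ shows that $U^{x\to y}$ is uniform on $\{\pi:\pi x=y\}$.

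**Lemma 5.** There is a matrix $G$ on $X_k$, having a fast listing with denominator 1 and moderate length, such that
$$\sum_{x,y}G(x,y)\,U^{x\to y}\equiv N\delta_{\mathrm{id}}.\tag{1}$$

*Proof.* We use standard facts about the irreducible characters $\chi_\lambda$ of $S_n$ and their degrees $d_\lambda$ [JK].

By Young's rule, the constituents of the permutation module on $X_k$ are exactly the $\lambda$ with $\lambda_1\ge n-k$. In particular, $d_\lambda\le N$ for these $\lambda$. Put
$$\Psi=\sum_{\lambda_1\ge n-k}d_\lambda\chi_\lambda.$$
The measure $\Psi\cdot U$ is the sum of the corresponding central idempotents, so $\Psi\cdot U\equiv\delta_{\mathrm{id}}$. It therefore suffices to write
$$\Psi(\pi)=\sum_{x,y}G(x,y)\mathbf 1[\pi x=y].\tag{2}$$

Each of these partitions has at most $k+1$ parts. The Jacobi–Trudi formula states that
$$\chi_\lambda=\sum_{w\in S_{k+1}}\operatorname{sgn}(w)\,\xi_{\alpha},\qquad \alpha_i=\lambda_i-i+w(i).$$
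Here $\xi_\alpha(\pi)$ counts ordered partitions of $[n]$ into $\pi$-invariant blocks of sizes $\alpha_1,\dots,\alpha_{k+1}$. It is zero if some $\alpha_i<0$. Note that $j=n-\alpha_1\le k$.

Encode an ordered partition of type $\alpha$ by a tuple $x\in X_k$: list blocks $2,\dots,k+1$, each in increasing order, and then the $k-j$ smallest points of block 1. Call $y\in X_k$ *compatible* with $x$ if its first $j$ entries rearrange those of $x$ within blocks. The partition is $\pi$-invariant exactly when $\pi x$ is compatible with $x$.

Thus (2) holds if $G(x,y)$ is the sum of $\operatorname{sgn}(w)d_\lambda$ over those $(\lambda,w)$ for which $x$ is an encoding and $y$ is compatible with it.

To list row $x$, use the indices
$$\big((\lambda_2,\dots,\lambda_{k+1}),w,y,i\big)\in\{0,\dots,k\}^k\times S_{k+1}\times X_k\times[N].$$
Output $(\operatorname{sgn}w,y)$ if all the preceding conditions hold and $i\le d_\lambda$. Otherwise output sign 0. The hook length formula computes $d_\lambda$ fast, because all but $O(k)$ factors cancel. ∎

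For a signed measure $\eta$ and a real matrix $f$ on $X_k$, define
$$\Lambda(\eta)=2N\,G\,P_k(\eta),\qquad
\mathcal L_f\eta=\frac1{2N^2}\sum_{x,y}f(x,y)\,(\eta^{x\to y}-\eta).$$

When all entries of $f$ lie in $[-1,1]$, let $\mathcal M_f$ be the following random operation on a permutation $\pi$:

> Choose $x,y\in X_k$ uniformly and independently. With probability $(1+f(x,y))/2$, replace $\pi$ by $\pi^{x\to y}$.

As linear operators on signed measures, $\mathcal M_f=\mathcal M_0+\mathcal L_f$. Also $\mathcal M_0U=U$.

**Lemma 6.**

(a) If $\mu$ is an $r$-uniform signed measure and $\eta$ has total mass zero, then $\mathcal L_{\Lambda(\eta)}\mu\equiv\eta$.

(b) Suppose $f$ has a listing with denominator $Q_f$ and weight at most 1. Then a listing of $P_r(\eta)$ with denominator $Q$ gives a listing of $P_k(\mathcal M_f\eta)$ with the same weight and denominator $2N^2Q_fQ$. It makes at most one call to each given listing.

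*Proof.* Given $x,z\in X_k$, choose by a fixed fast rule a tuple $w\in X_r$ containing all their entries. Both $\pi z$ and $\pi^{x\to y}z$ can be computed fast from $\pi w$. Hence, for any signed measure $\nu$, row $z$ of $P_k(\nu^{x\to y})$ is the image of row $w$ of $P_r(\nu)$ under a fast map. The same holds for row $z$ of $P_k(\nu)$.

By (L4), $\mathcal M_f$ is the average of $2N^2Q_f$ deterministic operations, each either the identity or a forcing. This proves (b).

The same observation lets us replace $\mu$ by $U$ in (a). Multiplying (1) on the left by $\pi$ gives $\sum G(x,y)U^{x\to\pi y}\equiv N\delta_\pi$. Summing with weights $\eta(\pi)$ gives
$$\sum_{x,z}(GP_k(\eta))(x,z)\,U^{x\to z}\equiv N\eta.$$
The rows of $GP_k(\eta)$ sum to zero, so we may replace $U^{x\to z}$ by $U^{x\to z}-U$. Dividing by $N$ proves (a). ∎

### 3.3 Proof of Theorem 3

Take $\Gamma,\zeta,\tau,\mu$ from Lemma 4. Let $\beta$ be the law of $\mathcal M_0$ applied to $\tau$. By (L1) and (L3), $P_k(\beta-U)$ has a fast listing with moderate denominator and weight 2.

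Let $L_G$ be the length of the listing of $G$, and put $W=4NL_G$. Passing from $P_k(\eta)$ to $\Lambda(\eta)$ multiplies the weight of a listing by $W/2$ and preserves its denominator. Define, in this order,
$$f=-\frac1W\Lambda(\beta-U),\qquad
\eta=\mathcal M_f(\varphi-U),\qquad
g=-\Gamma W\Lambda(\eta).$$

The matrix $f$ has a fast listing with moderate denominator and weight 1. Thus $\mathcal M_f$ is defined, and $\eta$ has total mass zero.

By Lemma 6(b), $g$ has a listing whose denominator is $Q$ times a moderate integer and whose weight is at most $\frac12\Gamma W^2n^{-c_0k}$. Since $\Gamma$ and $W$ are moderate and do not depend on $\varphi$, we can fix $c_0$ so that this weight is at most 1.

The sampler has two branches.

1. With probability $W/(W+1)$, draw $\pi\sim\varphi$ and apply $\mathcal M_f$.
2. With probability $1/(W+1)$, draw $(\zeta,\tau)$ and apply $\mathcal M_{\zeta g}$ to $\tau$.

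By Lemma 6(a), the laws of the two branches satisfy
$$\nu_1=\mathcal M_fU+\eta\equiv U-\frac{\beta-U}{W}+\eta,$$
$$\nu_2=\beta+\frac1\Gamma\mathcal L_g\mu\equiv\beta-W\eta.$$
Therefore $(W\nu_1+\nu_2)/(W+1)\equiv U$.

By (L4), the branches use $QQ_1$ and $QQ_2$ seeds, with $Q_1,Q_2$ moderate. Only one branch is run, so $(W+1)QQ_1Q_2$ seeds suffice. The first branch calls the given sampler once, and the second calls the given listing at most once. The remaining assertions follow from the definition of forcing and the bound on the support of $\tau$. ∎

## 4. Proof of Theorem 2

Let $a\ge2$ be a large integer constant, fixed below. If $k>n/(4a)$, output $S_n$, which has size at most $n^{4ak}$. From now on assume $k\le n/(4a)$.

**A family with repetitions.** Put $V(\pi)=P_r(\delta_\pi)-J_r$. Its mean under $U$ is zero, and its squared Frobenius norm is at most $n^r$. Let $Q=(n)_r\,n^{2r+2c_0k}$. Choose $\theta_1,\dots,\theta_Q$ successively so that
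$$\Big\langle\sum_{i<t}V(\theta_i),\,V(\theta_t)\Big\rangle\le0.$$

The method of conditional expectations finds each $\theta_t$ in time $n^{O(k)}$, by fixing its values one at a time. Indeed, each required conditional probability of an event $\pi x=y$ is either zero or the reciprocal of an explicit falling factorial.

It follows that $\|\sum_tV(\theta_t)\|_F^2\le Qn^r$. Let $\varphi$ be the law of $\theta_t$ for uniform $t$. By Cauchy–Schwarz, each row of $P_r(\varphi-U)$ has $\ell_1$-norm at most $n^r/\sqrt Q\le n^{-c_0k}$. The matrix $QP_r(\varphi-U)$ is integral, so we can tabulate a listing with denominator $Q$ and weight $n^{-c_0k}$.

Theorem 3 now produces, in time $n^{O(k)}$, a $k$-wise uniform family $\pi_1,\dots,\pi_M$ with $M\le n^{c_1k}$. The constant $c_1$ does not depend on $a$.

**Removing repetitions.** Call a binary linear code *$k$-independent* if any $k$ coordinates of a uniform codeword are independent uniform bits. We use the following observation here and in Section 6.

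> **(★)** Fix disjoint transpositions, and let $\tau(v)$ be the product of those selected by a bit vector $v$. If $v$ is uniform on any coset of a $k$-independent code, then $P_k(\tau(v))$ is the same as for fully uniform $v$.

This holds because $k$ points meet at most $k$ of the transpositions.

There is a $k$-independent code $\mathcal C\subseteq\mathbb F_2^{ak}$ with $|\mathcal C|\le(6a)^k$. To construct it, choose the columns of a generator matrix greedily, avoiding all sums of fewer than $k$ earlier columns. There are fewer than $(3a)^k$ such sums.

Let $m=\lfloor\log_2n\rfloor$, and identify $2^m$ of the points with the cube $\{0,1\}^m$. In each direction $i$, fix $ak\le2^{m-1}$ edges. Let $\tau_i(v)$ transpose the edges selected by $v$. The map
$$(v_1,\dots,v_m)\longmapsto\tau_m(v_m)\circ\cdots\circ\tau_1(v_1)$$
is injective: coordinate $i$ can change only in step $i$, so the endpoints of each point's path determine that path.

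The cosets of $\mathcal C^m$ therefore give $2^{akm}/t$ disjoint sets of permutations, each of size $t=|\mathcal C|^m$. By (★), their uniform distributions all have the same $k$-tuple matrix $B$. Choose $a$ so that $2^a\ge(6a)^2\,4^{c_1}$. Since $n\le4^m$, there are at least $Mt$ of these sets.

For $s=1,\dots,M$, choose one such set $\mathcal T_s$ so that $\pi_s\circ\mathcal T_s$ avoids all earlier sets $\pi_i\circ\mathcal T_i$. This is possible because there are fewer than $Mt$ earlier permutations, and each excludes at most one choice.

The union has $Mt=n^{O(k)}$ distinct elements, and its $k$-tuple matrix is $BJ_k=J_k$. All steps take time $n^{O(k)}$. ∎

## 5. Listing the error of the Thorp shuffle

Fix a rational $\varepsilon\in(0,1)$. In this section $n$ is even and sufficiently large in terms of $\varepsilon$, and $1\le k\le n^{1-\varepsilon}$. Put
$$\ell=\lfloor k/2\rfloor,\qquad m=\lceil\log_2n\rceil.$$

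Identify the points with $\mathbb Z_n$. For $0\le i<n/2$, call the pair $\{i,i+n/2\}$ a *switch*. One *round* of the Thorp shuffle assigns an independent uniform bit $\xi_i$ to each switch and maps
$$i\mapsto2i+\xi_i,\qquad i+n/2\mapsto2i+1-\xi_i.$$

Thus a card at $z$ moves to $2z+b\pmod n$ for some bit $b$. We say that it *uses* $b$. Two cards at the same switch use opposite bits.

A *pass* consists of $3m$ rounds. Let $F$ be its matrix on $X_r$. An *$\ell$-junta* is a function on $X_r$ that depends on at most $\ell$ coordinates.

**Proposition 7.** There is a constant $\gamma=\gamma(\varepsilon)>0$ and a matrix $T$ such that:

- every row of $F-T$ is a sum of $\ell$-juntas;
- $T$ has a fast listing with moderate denominator and weight at most $n^{-\gamma k}$.

### 5.1 Inclusion–exclusion over cards

Fix a row $x\in X_r$, and start cards $1,\dots,r$ at $x_1,\dots,x_r$. For $S\subseteq[r]$, define *process $S$* as follows. All cards are *real* in rounds $1,\dots,m$. Only the cards of $S$ are real in rounds $m+1,\dots,3m$.

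The process reads a uniform coin string $\omega\in\{0,1\}^{3mr}$, with one coin for each round and card, ordered by round. Each card uses its own coin, with one exception: if two real cards share a switch, the card with larger index uses the complement of the other's coin.

Real cards follow the Thorp shuffle and occupy distinct positions. The other cards move independently. The *history* $b$ is the array of bits used by the cards. Together with $x$, it determines all positions.

Call a card *spoiled* in a history if at least one of the following holds:

- it uses bit 1 in every round $m+1,\dots,2m$;
- it shares a switch with another card, real or not, in some round after round $m$.

Call the history *bad* if more than $\ell$ cards are spoiled. These notions do not depend on $S$.

Let $B_a\in[0,4^m)$ be the integer whose binary digits are the last $2m$ bits used by card $a$, earliest first. If the card is at $z$ after round $m$, it ends at $4^mz+B_a\pmod n$. Call it *regular* if $B_a<n\lfloor4^m/n\rfloor$. An irregular card has $B_a>4^m-2^m$, so the first $m$ digits of $B_a$ are all 1. Hence every unspoiled card is regular.

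Define
$$q_S(b)=\Pr[\text{process }S\text{ has history }b]\cdot
\mathbf 1[\text{all cards outside }S\text{ are regular}].$$
These weights have two properties.

**(i)** The total $q_S$-weight of histories ending at $y\in\mathbb Z_n^r$ depends only on $(y_a)_{a\in S}$. Indeed, conditional on the first $m$ rounds, each card outside $S$ independently contributes the factor $\lfloor4^m/n\rfloor/4^m$, whatever its endpoint.

**(ii)** If $a\notin S$ is unspoiled in $b$, then $q_{S\cup\{a\}}(b)=q_S(b)$. The card is regular and is alone at its switch in each of the last $2m$ rounds, so declaring it real changes nothing.

Put
$$\Delta_A=\sum_{S\subseteq A}(-1)^{|A\setminus S|}q_S.$$
Möbius inversion gives $q_{[r]}=\sum_{A\subseteq[r]}\Delta_A$. For $y\in X_r$, define
$$T(x,y)=\sum_{|A|>\ell}\ \sum_{b\text{ ending at }y}\Delta_A(b).$$

The endpoint distribution of $q_{[r]}$ is $F(x,\cdot)$. By (i), each omitted set $A$ contributes an $\ell$-junta. This proves the first assertion of Proposition 7.

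By (ii), $\Delta_A(b)=0$ unless every card of $A$ is spoiled. So only bad histories contribute to $T$, and
$$T(x,y)=\sum_{|A|>\ell}\ \sum_{S\subseteq A}(-1)^{|A\setminus S|}
\sum_{\substack{b\text{ bad}\\ b\text{ ends at }y}}q_S(b).\tag{3}$$

### 5.2 Enumerating bad histories

To *enumerate a set with $L$ indices* means to give a fast map on $[L]$ that outputs each element of the set exactly once and otherwise outputs a failure symbol. We may always increase $L$.

The next lemma combines pessimistic estimators [Rag] with enumerative coding [Cov].

**Lemma 8.** Let $u=O(k\log n)$. Let $\Phi$ be a fast, nonnegative, rational-valued function on binary strings of length at most $u$. Suppose that
$$\Phi(v)\ge\tfrac12\big(\Phi(v0)+\Phi(v1)\big)\qquad(|v|<u),$$
and that on strings of length $u$ it is the indicator of a set $\Omega$. Then $\Omega$ can be enumerated with $\lfloor2^u\Phi(\varnothing)\rfloor$ indices.

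*Proof.* The integers $I(v)=\lfloor2^{u-|v|}\Phi(v)\rfloor$ satisfy $I(v)\ge I(v0)+I(v1)$. Give the root the interval $[I(\varnothing)]$. Inside the interval of $v$, give the first $I(v0)$ indices to $v0$ and the next $I(v1)$ to $v1$.

Given an index, descend through the intervals containing it, and fail if neither child contains it. Each leaf in $\Omega$ receives exactly one index. The other leaves receive none. ∎

**Lemma 9.** There is a constant $\gamma>0$ such that, given $x$ and $S$, the coin strings producing a bad history in process $S$ can be enumerated with $L\le n^{-2\gamma k}2^{3mr}$ indices. The number $L$ does not depend on $x$ or $S$.

*Proof.* Put $h=\lfloor\varepsilon(m-1)/8\rfloor$, so that $4^h\le n^{\varepsilon/4}$. Divide the last $2m$ rounds into at most $K=\lceil20/\varepsilon\rceil$ consecutive *epochs*, each of length at most $h$. Set $\gamma=\varepsilon/(36(K+1))$.

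**Step 1: witnesses.** Consider two types of events.

- *Type I* is specified by a set $A$ of at least $k/(2K+2)$ cards. The event is that all these cards use 1 throughout rounds $m+1,\dots,2m$.
- *Type II* is specified by the last round $t$ of an epoch, a set $A$ of $2p$ cards, and a $p$-set $Z\subseteq\mathbb Z_n$, where $k/(6K+6)\le p\le k$. The event is that after round $t$ all cards of $A$ lie in
$$Y=\{z:\operatorname{dist}(z,Z)<2^h\},$$
where distance is cyclic.

For every bad history, we can find fast one of these events that it satisfies. More than $k/2$ cards are spoiled. So either a Type I event holds, or in some epoch the set $A'$ of cards sharing a switch has size at least $k/(2K+2)$.

In the second case, join two cards of $A'$ if they share a switch during that epoch. This graph has no isolated vertices. The smaller colour class of a two-coloured spanning forest is a dominating set of size at most $p=\lfloor|A'|/2\rfloor$. Also $p\ge|A'|/3$.

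Two cards sharing a switch are at distance at most 1 after that round. Each later round changes a distance $d$ to at most $2d+1$. They are therefore at distance less than $2^h$ at the end of the epoch. Let $Z$ consist of the dominating cards' positions at that time, padded to size $p$. Let $A$ consist of $2p$ cards of $A'$. The resulting Type II event holds.

Break all ties by a fixed rule, and call the event found the history's *witness*.

**Step 2: estimators.** For each event, we define a function $\Phi$ at the end of each round. Its conditional expectation will not increase from one round to the next, and its final value will be the indicator of the event.

For Type I, set $\Phi=0$ once the event has been violated. Otherwise set $\Phi=2^{-|A|j}$, where $j$ of the rounds $m+1,\dots,2m$ remain. In any round, the conditional probability that all cards of $A$ use 1 is either $2^{-|A|}$ or zero. So $\Phi$ has the required properties, and
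$$\Phi(\varnothing)=2^{-m|A|}\le n^{-3\gamma k}.\tag{4}$$

For Type II and $0\le s\le t$, let $\phi_s(z)$ be the probability that $2^{t-s}z+B\pmod n$ lies in $Y$, where $B$ is a uniform integer in $[0,2^{t-s})$. This is fast to compute because $Y$ is a union of $p$ arcs. It satisfies
$$\phi_s(z)=\tfrac12\big(\phi_{s+1}(2z)+\phi_{s+1}(2z+1)\big).$$
After round $s\le t$, put
$$\Phi=\prod_{a\in A}\phi_s(\text{position of }a),$$
and keep it constant after round $t$.

The expectation over one round factors over coins. A card of $A$ that shares its coin with no other card of $A$ preserves its factor in expectation. Two real cards of $A$ at the same switch, one of them at $z$, contribute
$$\phi_{s+1}(2z)\,\phi_{s+1}(2z+1)\le\phi_s(z)^2,$$
and the right side is their previous contribution. So $\Phi$ has the required properties. This is the usual negative-correlation argument for exclusion processes [Lig].

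Since $2^t\ge n$ and $|Y|\le2^{h+1}p$, we have $\phi_0\le2|Y|/n\le2^{h+2}p/n$. For fixed $t$ and $A$, the resulting bounds on $\Phi(\varnothing)$ sum over $Z$ to
$$\binom np\Big(\frac{2^{h+2}p}{n}\Big)^{2p}
\le\Big(\frac{48\cdot4^hp}{n}\Big)^p
\le n^{-\varepsilon p/2}\le n^{-3\gamma k}.\tag{5}$$

For either type, define $\Phi$ partway through a round as the conditional expectation of its value at the end of that round. This again factors over coins and is fast to compute. Lemma 8 now applies.

**Step 3: combining the enumerations.** Group the events by their type, the set $A$, and, for Type II, the round $t$. There are at most $(K+1)2^r$ groups. Within a Type II group, allot $\lfloor2^{3mr}(2^{h+2}p/n)^{2p}\rfloor$ indices to each $Z$.

By (4) and (5), each group needs at most $n^{-3\gamma k}2^{3mr}$ indices. Its allotment depends only on its type and $|A|$. Pad all groups to the largest allotment, so that an index can be decoded fast.

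Keep an enumerated string only if its history is bad and the current event is its witness. Each bad string then appears exactly once. For large $n$, the total number of indices is at most
$$(K+1)4^kn^{-3\gamma k}2^{3mr}\le n^{-2\gamma k}2^{3mr}.\qquad∎$$

**Completion of the proof of Proposition 7.** Index the terms of (3) by a pair $S\subseteq A\subseteq[r]$ and an index from Lemma 9. Recover the coin string and run process $S$.

Output sign $(-1)^{|A\setminus S|}$ and the endpoint $y$, provided the enumeration succeeds, $|A|>\ell$, all cards outside $S$ are regular, and $y\in X_r$. Otherwise output sign 0.

This is a fast listing of $T$ with the moderate denominator $2^{3mr}$. Its weight is at most $3^rn^{-2\gamma k}\le n^{-\gamma k}$ for large $n$. ∎

### 5.3 A short seed for the switches

We use a small-bias generator in the style of [NN, AGHP], chosen so that its biases can be computed exactly. The field $\mathbb F_{2^q}$ can be constructed deterministically in time $\mathrm{poly}(q)$ [Sho].

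**Lemma 10.** For fixed positive integers $c,d$, there is a random permutation $\theta$ with a fast sampler and moderately many seeds, such that $P_r(\theta)-F^d$ has a fast listing with moderate denominator and weight at most $n^{-ck}$.

*Proof.* Put $R=3md$ and $u=rR$. Choose $q=O(k\log n)$ with
$$2^q\ge\max(nR,\ u2^un^{ck}).$$
Label the pairs (round, switch) of an $R$-round shuffle by distinct elements $a\in\mathbb F_{2^q}$. For a uniform seed $(v,z)\in\mathbb F_{2^q}^2$, let $\theta$ be the shuffle with switch bits
$$\xi_a=\Big\langle v,\ \sum_{i=0}^{u-1}(az)^i\Big\rangle.$$
The inner product is over $\mathbb F_2$ in a fixed basis, and $0^0=1$. Both $\theta$ and $\theta^{-1}$ can be evaluated fast.

For a nonempty set $\alpha$ of at most $u$ labels, the polynomial
$$p_\alpha(Z)=\sum_{i=0}^{u-1}\Big(\sum_{a\in\alpha}a^i\Big)Z^i$$
is nonzero by the Vandermonde determinant. Let $t_\alpha<u$ be its number of distinct roots in $\mathbb F_{2^q}$. Averaging first over $v$ gives
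$$\mathbb E(-1)^{\sum_{a\in\alpha}\xi_a}=t_\alpha/2^q.$$
We can compute $t_\alpha=\deg\gcd(p_\alpha,Z^{2^q}-Z)$ fast, by repeated squaring modulo $p_\alpha$.

Fix $x\in X_r$ and a history $b\in\{0,1\}^u$ of the $r$ cards over all $R$ rounds. Either $b$ is impossible for every setting of the switches, or it occurs exactly when a set $H$ of at most $u$ switch bits takes prescribed values $\xi_a^*$. We can decide which case holds, and find $H$ and $\xi^*$, fast.

In the second case, independent switch bits give $b$ probability $2^{-|H|}$. Fourier expansion gives
$$\Pr_{v,z}[b]-2^{-|H|}
=\frac1{2^{q+u}}\sum_{\varnothing\ne\alpha\subseteq H}
(-1)^{\sum_{a\in\alpha}\xi_a^*}\,t_\alpha\,2^{u-|H|}.$$

Use indices $(b,w,i)\in\{0,1\}^u\times\{0,1\}^u\times[u]$, with the first $|H|$ bits of $w$ specifying $\alpha$. If $b$ is possible, $\alpha\ne\varnothing$ and $i\le t_\alpha$, output the displayed sign and the endpoint of $b$. Otherwise output sign 0.

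This lists $P_r(\theta)-F^d$ with denominator $2^{q+u}$ and weight $u2^{u-q}\le n^{-ck}$. ∎

## 6. Proof of Theorem 1

We may assume that $\varepsilon\in(0,1)$ is rational. For $n$ bounded in terms of $\varepsilon$, take all of $S_n$. Suppose first that $n$ is large and even.

**The recursion.** We construct a sampler with $M_k$ seeds for a $k$-uniform permutation. For $k=0$, use the identity, with $M_0=1$.

For $k\ge1$, let $\sigma$ be the permutation already constructed for $\ell=\lfloor k/2\rfloor$. Write $D=P_r(\sigma)$ and $J=J_r$. Take $F,T,\gamma$ from Proposition 7. We claim that for every $d\ge0$,
$$F^d(D-J)=T^d(D-J).\tag{6}$$

If $\pi$ is $\ell$-uniform, so is $\pi^{-1}$. Thus every $\ell$-junta $\psi$, viewed as a row vector, satisfies
$$(\psi P_r(\pi))(y)=\mathbb E\,\psi(\pi^{-1}y)=(\psi J)(y).$$
Now $F^iD$ is the matrix of an $\ell$-uniform permutation, and $F^iJ=J$. Since the rows of $F-T$ are sums of $\ell$-juntas,
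$$(F-T)F^i(D-J)=0.$$
Hence $F^{i+1}(D-J)=TF^i(D-J)$, and (6) follows by induction.

Put $c=c_0+1$ and $d=\lceil c/\gamma\rceil$. Take $\theta$ from Lemma 10, independent of $\sigma$, and let $\varphi$ be the law of $\sigma\circ\theta$. By (6),
$$P_r(\varphi-U)=P_r(\theta)(D-J)
=\big(P_r(\theta)-F^d+T^d\big)(D-J).$$

The first factor on the right has a fast listing with moderate denominator and weight at most $2n^{-ck}$. The second has a listing with denominator $M_\ell\,(n)_r$ and weight 2. Their product has weight at most $4n^{-ck}\le n^{-c_0k}$.

Both the denominator of this listing and the number of seeds for $\varphi$ are $M_\ell$ times a moderate integer. They therefore have a common multiple of the same form. Theorem 3 gives a sampler for a $k$-uniform permutation with
$$M_k\le M_{\lfloor k/2\rfloor}\,n^{c'k},$$
where $c'$ depends only on $\varepsilon$. Consequently $M_k\le n^{2c'k}$.

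**Running time.** Every seed count, length and denominator above can be computed fast. By Theorem 3, one run of the sampler for $k$ calls the sampler for $\lfloor k/2\rfloor$ at most once. It evaluates the returned permutation on $O(k)$ points and does $\mathrm{poly}(k,\log n)$ further work.

By induction, its output is a composition of $O(\log(2k))$ factors. Each is either a shuffle from Lemma 10 or a permutation moving $O(k)$ points, given by a table. Producing this description and evaluating it in either direction are therefore fast.

**Odd $n$.** For large $n$ we have $k\le(n-1)^{1-\varepsilon/2}$. Construct a $k$-uniform permutation $\sigma$ of $[n-1]$ and extend it by fixing $n$. Output $(n\ i)\circ\sigma$ for an independent uniform $i\in[n]$, where $(n\ n)$ is the identity.

The extended $\sigma$ has the same $k$-tuple matrix as a uniform element of $S_{n-1}$. Substituting that uniform element would make the output uniform on $S_n$. Hence the output is $k$-uniform.

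**Distinct permutations.** We now have a fast family $(\pi_s)_{s\in[M]}$ with $M$ moderate, possibly with repetitions. Put $m=\lceil\log_2n\rceil$ and $b=km+\lceil\log_2M\rceil$. Since $b=O(k\log n)$, we have $2b\le n$ for large $n$.

Evaluate the polynomials of degree less than $k$ over $\mathbb F_{2^m}$ at $b$ distinct points, and keep the first bit of each value. This gives a $k$-independent code $\mathcal C\subseteq\mathbb F_2^b$ of dimension at most $km$. By Gaussian elimination, we can index its codewords fast and compute representatives $v_s$, for $s\in[M]$, of distinct cosets.

Define
$$\tau(v)=\prod_{i=1}^b(2i-1\ \ 2i)^{v_i},\qquad
\iota(\pi)_i=\mathbf 1[\pi(2i-1)>\pi(2i)].$$
Then $\iota(\pi\circ\tau(v))=\iota(\pi)+v$. For $s\in[M]$ and $w\in\mathcal C$, put
$$\pi_{s,w}=\pi_s\circ\tau\big(\iota(\pi_s)+v_s+w\big).$$

These permutations are distinct, because $\iota(\pi_{s,w})=v_s+w$. By (★), for uniform $w$ the right-hand factor has a $k$-tuple matrix $B$ that does not depend on $s$. The whole family therefore has matrix $BJ_k=J_k$.

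It has $M|\mathcal C|=n^{O(k)}$ members, each of which can be evaluated and inverted fast. This proves Theorem 1. ∎

## References

[AAKMRX] N. Alon, A. Andoni, T. Kaufman, K. Matulef, R. Rubinfeld, N. Xie. Testing k-wise and almost k-wise independence. STOC 2007.

[AGHP] N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost k-wise independent random variables. *Random Structures & Algorithms* 3 (1992).

[AGM] N. Alon, O. Goldreich, Y. Mansour. Almost k-wise independence versus k-wise independence. *Information Processing Letters* 88 (2003).

[AL] N. Alon, S. Lovett. Almost k-wise vs. k-wise independent permutations, and uniformity for general group actions. *Theory of Computing* 9 (2013).

[Cov] T. Cover. Enumerative source encoding. *IEEE Transactions on Information Theory* 19 (1973).

[DCM] Z. Du, S. Cheng, X. Ma. Low-depth random unitaries without ancillae. arXiv:2609.06528 (2026).

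[FPY] H. Finucane, R. Peled, Y. Yaari. A recursive construction of t-wise uniform permutations. *Random Structures & Algorithms* 46 (2015).

[HS1] N. Harvey, A. Sahami. Explicit orthogonal arrays and universal hashing with arbitrary parameters. arXiv:2405.08787 (2024).

[HS2] N. Harvey, A. Sahami. Explicit and near-optimal construction of t-rankwise independent permutations. APPROX/RANDOM 2024.

[JK] G. James, A. Kerber. *The Representation Theory of the Symmetric Group.* Addison-Wesley, 1981.

[Kas] M. Kassabov. Symmetric groups and expander graphs. *Inventiones Mathematicae* 170 (2007).

[KLP] G. Kuperberg, S. Lovett, R. Peled. Probabilistic existence of regular combinatorial structures. *Geometric and Functional Analysis* 27 (2017).

[KM] D. Koller, N. Megiddo. Constructing small sample spaces satisfying given constraints. *SIAM Journal on Discrete Mathematics* 7 (1994).

[KNR] E. Kaplan, M. Naor, O. Reingold. Derandomized constructions of k-wise (almost) independent permutations. RANDOM 2005; *Algorithmica* 55 (2009).

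[Lig] T. Liggett. *Interacting Particle Systems*, Chapter VIII. Springer, 1985.

[NN] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SIAM Journal on Computing* 22 (1993).

[OSP] R. O'Donnell, R. Servedio, P. Paredes. Explicit orthogonal and unitary designs. arXiv:2310.13597 (2023).

[OZ] R. O'Donnell, Y. Zhao. On closeness to k-wise uniformity. APPROX/RANDOM 2018.

[Rag] P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. *Journal of Computer and System Sciences* 37 (1988).

[Sho] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Mathematics of Computation* 54 (1990).

[Tho] E. Thorp. Nonrandom shuffling with applications to the game of Faro. *Journal of the American Statistical Association* 68 (1973).
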